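\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\L{\Lambda}\def\KK{\mathcal K}\def\ve{\varepsilon}

\begin{document}
\title{Secant defectivity of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(k,n)$, $3\le k\le n/2$, be a Grassmannian in its Pl\"ucker embedding. Baur, Draisma and de Graaf conjectured that its secant varieties have the expected dimension, with four exceptions, and checked this for $n\le16$. We prove the conjecture. This determines the rank of a general alternating tensor of any order in any dimension.
\end{abstract}
\maketitle

\section{Introduction}

A general skew-symmetric matrix of size $n$ needs $\lfloor n/2\rfloor$ summands of rank two, although a count of parameters suggests about $n/4$. Symmetric matrices behave in the same way. For symmetric tensors of higher order, the theorem of Alexander and Hirschowitz \cite{AH} says that the count is correct, with four exceptions. Our subject is the corresponding statement for alternating tensors.

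Let $G(k,n)\subset\PP(\L^k\CC^n)$ be the Grassmannian of $k$-dimensional subspaces, and put
\[N=\binom nk,\qquad d=k(n-k)+1.\]
The secant variety $\sigma_s(G(k,n))$ is the closure of the union of the spans of $s$ points of $G(k,n)$. Its \emph{expected dimension} is $\min(sd,N)-1$. The Grassmannian is \emph{nondefective} if this value is attained for every $s$.

For $3\le k\le n/2$, four exceptions were found by Schouten and by Catalisano, Geramita and Gimigliano \cite{CGG}. Baur, Draisma and de Graaf conjectured that there are no others \cite[Conjecture 4.1]{BDG}. The conjecture was verified by computer for $n\le15$ in \cite{McG} and for $n\le16$ in \cite{BDG}; see the introduction of \cite{AOP}, where dimensions are projective. It is known for $s\le12$ \cite{Bor}. Abo, Ottaviani and Peterson \cite{AOP} proved it for $k=3$ outside an interval of $O(n)$ values of $s$. Blomenhofer and Casarotti \cite{BC} proved it whenever $|s-N/d|\ge d$. These results leave open the values of $s$ nearest to $N/d$, which imply all the others. Our main result is the following.

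\begin{theo}\label{main}
Let $3\le k\le n/2$. Then $\sigma_s(G(k,n))$ has the expected dimension if and only if $(k,n,s)$ is not one of
\[(3,7,3),\quad(4,8,3),\quad(4,8,4),\quad(3,9,4).\]
\end{theo}

\begin{rem}
It follows that a general element of $\L^k\CC^n$ has rank $\lceil N/d\rceil$, except for $\L^3\CC^7$, where the rank is $4$. With \cite[Theorem 1.5]{MM} it also follows that, for $n\ge10$ and $s\le N/d-1$, a general tensor of rank $s$ has a unique decomposition.
\end{rem}

The proof is an induction from $n-2$ to $n$. It starts from the published cases $n\le16$ and uses no other computer calculation. As in the Horace method \cite{AH}, we degenerate tangent spaces so that they split among smaller Grassmannians. The splitting produces linear subspaces of these Grassmannians, about which the induction hypothesis says nothing. In \S\ref{coll} we use the fundamental forms to show that such subspaces can be exchanged, without loss, for tangent spaces and general points. In \S\ref{deg} we list the degenerations, and show how to move conditions from one summand to another when the numbers do not match. In \S\ref{app} we treat the cases $k\ge5$, $k=4$ and $k=3$. The parameters for small $n$ are tabulated in the appendix.

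Several ideas are borrowed. The degenerations of \S\ref{deg} are variants of the differential Horace method \cite{AH}. Collisions were applied to secant varieties in \cite{GO}. The clusters of \S\ref{k3} imitate the degenerate pairs of lines of Hartshorne and Hirschowitz \cite{HH}. The exchange arguments in \S\ref{coll} are close to the stationarity lemma of \cite{BC}, and differentiating a relation among tangent spaces goes back to Terracini (see \cite{CC}).

\section{Notations and definitions}

\subsection{Configurations}
We work over $\CC$, with $U=\CC^n$ and $V=\L^kU$. A subspace of $U$ and its Pl\"ucker vector are denoted by the same letter. We use the following subspaces of $V$:
\begin{itemize}
\item the \emph{tangent space} $T_E=\L^{k-1}E\wedge U$, where $\dim E=k$;
\item the \emph{$\beta$-space} $F\wedge U$, where $\dim F=k-1$;
\item the \emph{$\alpha$-space} $\L^kE'$, where $\dim E'=k+1$;
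\item a \emph{point}, which is the span of a general vector.
\end{itemize}
A \emph{double} $\alpha$- or $\beta$-space is the sum of two spaces of that family through a common point of $G(k,n)$. A general line of $G(k,n)$ counts as two points, because a ratio of linear forms that is constant on all lines is constant.

A \emph{configuration} is a list of subspaces, each general in its family. Its \emph{size} is the sum of their dimensions. It has \emph{maximal rank} if its sum is direct or equal to $V$. Specializing a configuration can only lower the dimension of its span.

Put $r=\lfloor N/d\rfloor$. By Terracini's lemma, $G(k,n)$ is nondefective if and only if $t$ tangent spaces and $x$ points span $V$ for
\begin{equation}\label{tx}
(t,x)=(r,\,N-rd)\quad\text{and}\quad(t,x)=(r+1,\,0).
\end{equation}
The second case is superfluous if $d\mid N$. We write $\sigma=td-N$.

\subsection{Fundamental forms}
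Identify an affine chart of $G(k,n)$ with the $k\times(n-k)$ matrices. Then $V^*$ is the span of the minors of all sizes. A $\beta$-space is obtained by letting one row of a matrix vary, and an $\alpha$-space by letting one column vary.

Given $K\subset V^*$, put the origin at a general point. Let $\gr K$ be the span of the lowest-degree homogeneous parts of the elements of $K$. It is the limit of $K$ under dilations of the chart, which come from $GL(U)$. Its homogeneous components are the fundamental forms of the linear system $K$. Since the origin is general, \emph{$\gr K$ is stable under partial derivatives} \cite{GH}.

\section{Collisions of linear spaces}\label{coll}

Put $(m,\delta)=(k,n-k+1)$ for the family of $\beta$-spaces and $(m,\delta)=(n-k,k+1)$ for the family of $\alpha$-spaces. A \emph{group} is a collection of $m$ spaces of one family, a double space being counted twice. A group with $s$ members has size $d+s-1$.

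\begin{prop}\label{group}
Let $m\ge3$, let $W\subset V$ be any subspace, and let $\Gamma$ be the span of a general group with $s$ members. Then, for general $E$,
\[\codim(W+\Gamma)\le\max\bigl(0,\ \codim(W+T_E)-(s-1)\bigr).\]
Thus a group may be replaced by one tangent space and $s-1$ points.
\end{prop}

\begin{proof}
After transposing we may assume that the members vary rows. Let $\KK$ be the part of $\gr(W^\perp)$ of degree at least two, so that $\dim\KK=\codim(W+T_E)$. By semicontinuity it suffices to bound the space of forms $H=H_0+H_1+F$ vanishing on some group, where $H_0$ is constant, $H_1$ is linear and $F\in\KK$.

Choose a general basis of the rows. Give the rows to the members in order, starting with a double member if there is one. Let the $j$-th member pass through a matrix $A_j$. Then $H$ vanishes on it if $H(A_j)=0$ and the derivatives of $H$ at $A_j$ in the rows of that member vanish. The derivative conditions determine $H_1$ from $F$. There remain $s-1$ equations
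\[\phi_1(F)=\dots=\phi_s(F),\qquad \phi_j(F)=F(A_j)+H_1(A_j).\]
We must choose the $A_j$ so that they have rank $\min(s-1,\dim\KK)$.

\emph{Restriction to rows.} Let $\rho_i$ be the rank of the restriction of $\KK$ to the matrices supported on the first $i$ rows. Then $\rho_1=0$, and $\rho_i$ increases strictly until it reaches $\dim\KK$. Indeed, suppose $\rho_i=\rho_{i+1}$. Exchanging one general row at a time, we see that a form in the common kernel vanishes on all matrices of rank $i+1$. Hence $\KK$ has no element of degree $i+1$. By stability under derivatives it has none of higher degree, and the kernel is zero.

\emph{Adding a member.} Suppose that $A_1,\dots,A_{j-1}$ are supported on the $i$ rows of the first $j-1$ members. Take $A_j$ general on these rows. The earlier equations do not change, and $\phi_j(F)$ equals $F(A_j)$ plus a linear function of $A_j$. If $\rho_i\ge\min(j-1,\dim\KK)$, the new equation therefore cuts the solution space of the previous ones, unless that space is zero. When the first member is double we have $i\ge j$, and we conclude by starting from $A_1=0$.

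\emph{Single members.} Fix $c\ge3$, and let $v_j$ be a general matrix supported on row $j$, with indices modulo $c$. Take $A_j=v_{j+1}$ for $j\le c$. Then $\phi_j(F)=-F(v_{j+1}+v_{j+2})$. Let $v_1$ and $v_c$ tend to zero at the same rate. The $c-1$ equations degenerate to
\[\psi_j(F):=F(v_j+v_{j+1})=0,\qquad 1\le j<c.\]
We claim that these have maximal rank on the quadratic part of $\KK$. Extend $(v_j)$ to an infinite sequence of general matrices of rank one, and let $p$ be maximal with $\psi_1,\dots,\psi_p$ independent. Any $p$ consecutive $\psi_j$ are independent and span the next one, so all such windows have the same span. This span contains $\psi_{p+2}$, which is evaluation at a matrix of rank two chosen independently of $\psi_1,\dots,\psi_p$. So it is the whole dual of the quadratic part, which proves the claim.

If $\KK$ is quadratic we take $c=m$. Otherwise $\KK$ contains a cubic. Its derivatives in the first three rows give $\rho_3\ge3$, so $\rho_i\ge\min(i,\dim\KK)$ for $i\ge3$. We then take $c=3$ and add the other members one by one.
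\end{proof}

To \emph{reduce} a configuration, form as many groups as possible and replace them as in Proposition \ref{group}. In all our applications the double spaces can be put into groups, so only single spaces are left over.

\begin{coro}\label{red}
Let $G(k,n)$ be nondefective, $3\le k\le n-3$. Suppose that a configuration reduces to $t$ tangent spaces, $P$ points and some leftover spaces. Put $J=N-td$. The sums below run over the families with leftovers.
\begin{enumerate}
\item[(a)] The rank is maximal if $J\le0$, or $J\ge\sum m\delta$, or $P\ge\sum(m-1)\delta$.
\item[(b)] If $0<J\le d$ and $j\ge1$ spaces of one family are left, the span has codimension at most $\max\bigl(0,J-P-1-j(J-1)/m\bigr)$.
\item[(c)] Let $y$ count the points and single spaces before reduction. The rank is maximal if only one family occurs and $y\ge m(\delta+1)$. It is also maximal if no double space occurs, $k\le n-k$, and $y\ge\frac k{k-1}(2d+n-6)$.
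\end{enumerate}
\end{coro}

\begin{proof}
For (a), omit the points and complete the leftovers to groups. The result has maximal rank by Proposition \ref{group}. It is direct if $J\ge\sum m\delta$. Otherwise it spans, and removing the added spaces costs at most $\sum(m-1)\delta$ dimensions.

For (b), let the $j$ spaces pass through a general point $E$. Then $m$ such spaces would span $T_E$, and their successive contributions modulo $E$ do not increase.

For (c), each family contributes at least $\frac{m-1}m(y'-m)$ points, where $y'$ is the number of its single spaces. Now apply (a).
\end{proof}

\section{Degenerations of tangent spaces}\label{deg}

Write $U=L\oplus M$ with $M=\langle u_1,u_2\rangle$. Put
\[l=n-2,\quad e=l-k,\quad N_i=\binom l{k-i},\quad d_i=(k-i)(e+i)+1,\quad N_+=2N_1+N_2.\]
Then $V=V_0\oplus V_1\oplus V_2$, where
\[V_0=\L^kL,\qquad V_1=\L^{k-1}L\wedge M=V'\oplus V'',\qquad V_2=\L^{k-2}L\wedge u_1\wedge u_2.\]
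The \emph{middle blocks} $V'$ and $V''$ correspond to $u_1$ and $u_2$.

Let $\gamma_\zeta$ multiply $V_2$ by $\zeta^{-1}$ and fix $V_0\oplus V_1$. To prove that a configuration spans, we may move its members with $\zeta$, apply $\gamma_\zeta$, and let $\zeta\to0$.

\begin{lemm}\label{types}
Each of the following direct sums is such a limit of tangent spaces, and so is its mirror image under $u_1\leftrightarrow u_2$. Each component is general in its block.
\[\begin{array}{c|c|cccc}
\text{type}&\text{order}&V_0&V'&V''&V_2\\\hline
\mathrm{I}&V_0,V',V'',V_2&T&\alpha&\alpha&0\\
\mathrm{II}&V_0,V',V_2,V''&T&\alpha&\text{point}&\alpha\\
\mathrm{III}&V_0,V_2,V',V''&T&\text{line}&\text{point}&\text{double }\alpha\\
\mathrm{IV}&V',V_0,V_2,V''&\beta&T&\text{point}&\alpha\\
\mathrm{V}&V_2,V_0,V',V''&\text{double }\beta&\text{line}&\text{point}&T\\
\mathrm{VI}&V_2,V',V_0,V''&\beta&\beta&\text{point}&T\\
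\mathrm{VII}&V_2,V',V'',V_0&0&\beta&\beta&T
\end{array}\]
\end{lemm}

\begin{proof}
Write $L=G\oplus\langle p_1,p_2\rangle\oplus L^\circ$ with $\dim G=k-2$, and put $z_i=p_i+u_i$. The tangent space at $G\wedge z_1\wedge z_2$ is the direct sum of
\begin{gather*}
G\wedge z_i\wedge L^\circ,\qquad G\wedge p_i\wedge u_i,\qquad \L^{k-3}G\wedge z_1\wedge z_2\wedge L^\circ,\qquad \L^{k-3}G\wedge z_1\wedge z_2\wedge u_i
\end{gather*}
for $i=1,2$, and of $G\wedge(z_1\wedge\langle p_2,u_2\rangle+\langle p_1,u_1\rangle\wedge z_2)$. Rescale $u_1,u_2$ by powers of $\zeta$ and apply $\gamma_\zeta$. The four blocks are multiplied by arbitrary powers $\omega_0,\omega',\omega'',\omega_2$ of $\zeta$, subject to $\omega_0\omega_2=\zeta^{-1}\omega'\omega''$. Each listed order of dominance is compatible with this relation. The last summand tends to the sum of its components in the first three blocks of the order. Every other summand tends to its component in the first block that it meets. This gives the table.
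\end{proof}

Now suppose that a graded limit has been chosen for every member of a configuration. Single out $a'$ members of type I, at planes $E_i\subset L$, and call them \emph{mobile}. Put $A_i=\L^{k-1}E_i\wedge M$. Single out also $g$ members of type II, and call them \emph{carriers}. A carrier at $F\wedge p\subset L$ has components $T_{F\wedge p}$, $\L^{k-1}(F\wedge p)\wedge u$, $F\wedge u'$ and $\L^{k-2}F\wedge u\wedge u'$, where $u,u'$ is a basis of $M$.

Let $W_1\subset V_1$ and $W_2\subset V_2$ be spanned by the components of the members that are not mobile. Put
\[\kappa=\codim_{V_2}W_2,\qquad W'=W_1+\sum_{\rm carriers}T_F\wedge u,\]
where $T_F\subset\L^{k-1}L$.

\begin{lemm}\label{transfer}
Let $\ve\ge0$, and assume the following.
\begin{enumerate}
\item The components in $V_0$ span it. If the component of each carrier is replaced by $F\wedge L$, they span a subspace of codimension at most $(k-1)eg-\ve$.
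\item We have $V_1=W_1+\sum A_i$ and $\dim W'=\dim W_1+(k-1)eg$. Moreover $\dim W_1+2ka'+\ve\ge\dim V_1+\kappa$.
\end{enumerate}
If the original configuration does not span, there exist $0\ne\omega\in W_2^\perp\subset\L^{k-2}L^*$ and $\xi_i\in A_i$, not all zero, with $\sum\xi_i\in W'$ and the following property. Each nonzero $u_1$- or $u_2$-component of $\xi_i$ is a hyperplane of $E_i$ on which $\omega$ vanishes.
\end{lemm}

\begin{proof}
We use different limits for the carriers and the mobile members.

Put each carrier at $F\wedge(p+u)$. Its limit contains $F\wedge L$, its former components in $V_1$ and $V_2$, and the vectors $\theta\wedge(p+u)$ with $\theta\in T_F$.

Move $E_i$ by $1+\zeta y_i$, where $y_i\in\operatorname{Hom}(L,M)$ acts on $V$ as a derivation. The limit is $T_{E_i}\oplus\{\xi+y_i\xi:\xi\in A_i\}$, with $T_{E_i}\subset V_0$.

Modulo $V_2$ these limits span $V$. By (1), the carriers have at least $\ve$ independent relations $\sum\theta\wedge p\equiv0$ with the other components in $V_0$, where each $\theta$ is taken modulo $\L^{k-1}(F\wedge p)$. They give vectors $\sum\theta\wedge u$ in the span. These generate a space $\Delta\subset W'$, independent of $y=(y_i)$, of dimension at least $\ve$ modulo $W_1$.

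By (2), the space $S=\{(\xi_i):\sum\xi_i\in W_1+\Delta\}$ has dimension at least $\kappa$. The span contains the image of
\[\Phi_y:S\to V_2/W_2,\qquad(\xi_i)\mapsto\sum y_i\xi_i.\]
If $\Phi_y$ is never onto, choose $y$ of maximal rank. Take $\xi\ne0$ in its kernel and $\omega\ne0$ annihilating its image. Maximality of the rank gives $\omega(\Phi_{y'}\xi)=0$ for every $y'$, which is the stated property.
\end{proof}

\section{Application: nondefectivity of Grassmannians}\label{app}

Let $n\ge17$ and $3\le k\le n/2$, and assume Theorem \ref{main} for smaller $n$. We prove that the configurations \eqref{tx} span. The \emph{excess} of a block is the size of its components minus its dimension.

\subsection{The varieties $G(k,n)$ with $k\ge5$}

We use $a$ members of types I--III, $b$ of type IV, $f$ of type V, $q-b$ of type VI and $c$ of type VII. Before any point is added, the excess of $V_1\oplus V_2$ is
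\begin{equation}\label{chi}
\chi=2kt+(k-1)eq+(k-2)ef+(ke+1)c-N_+.
\end{equation}
We shall choose $\chi$ between $0$ and $\sigma$. If $\chi<0$, we put $-\chi$ points in $V_2$ and the others in $V_0$. Then $V_0$ and $V_1\oplus V_2$ both have nonnegative excess.

Give type I to all $a$ members for the moment, and let $z',z''$ be the excesses of the middle blocks. Their sum is
\[z=N_2+\chi-(q-b+f+c)d_2-(k-1)b.\]
Use mirror images alternately within each type, so that $|z'-z''|\le d_1$. Put $B=(2k-3)(k-2)$, and suppose that
\begin{equation}\label{window}
d_1+2B\le z\le(k-1)a.
\end{equation}
Then $z',z''\ge B$. Changing type I to II or III lowers $(z',z'')$ by $(0,k-1)$ or $(k-2,k-1)$. Use at most $k-2$ members of type III, and at most $k-2$ of its mirror image, to make $z'$ and $z''$ divisible by $k-1$. Then use type II and its mirror image to make them zero. At most $z/(k-1)\le a$ members are changed.

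All four blocks now have nonnegative excess. It remains to obtain \eqref{window} and to check that Corollary \ref{red} applies in each block.

For $k=5$, $n\le21$, and for $(k,n)=(6,17)$, take $b=q$ and the values of Table \ref{t5}. They satisfy \eqref{window}, and parts (a) and (b) of the corollary apply.

In the other cases, once $\chi$ is chosen, \eqref{chi} has a unique integer solution with $0\le c<e$ and $0\le f\le k-2$. Take $\chi=0$, except when $k=5$ and $22\le n\le33$. In that range we can choose $|\chi|<e$ with $c\le3$. Indeed, $c=0$ is possible whenever $|\sigma|\ge e-1$. The only other cases are $t=r$ with $n=25,30,31$, where we take $(\chi,c)=(-1,0),(0,3),(-2,0)$.

Put $m=n-k$, $\rho=N_1/d$ and $q^*=\rho(2m+k+1/e)/m$. The identity $N_+-2kN/d=(k-1)eq^*$ and \eqref{chi} give
\[q\le q^*+1,\qquad q^*-1-\frac e{k-1}\le q+f+c\le q^*+2.\]
In our range, $\rho/d$ is at least $0.65$, $0.81$, $0.99$, $1.2$ for $k=5$, $6$, $7$, $\ge8$ respectively.

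First take $b=q$. Then
\[z\ge N_2\Bigl(1-\frac2k-\frac1m\Bigr)-(c+f)d_2-(k-1)+\chi\ge d_1+2B.\]
To check the last inequality, use $c+f\le6$ when $k=5$ and $n\le33$, and $c+f\le l-3$ otherwise. For $k=5,6$ it is then a polynomial inequality in $l$. For $k\ge7$ it follows from $0.6\binom l5\ge n(n^2/4+1)$.

Now lower $b$ one unit at a time until $z<d_1+d_2+2B$. Each step lowers $z$ by less than $d_2$. As long as $z\ge0$ we have
\[b\ge q+f+c-\frac{N_2}{d_2}-1\ge\frac{2(m-1)}m\rho-2-\frac e{k-1}\ge d,\]
so the process can be completed. Moreover
\[a\ge\frac{m-3}k\rho-3\ge2m+4k-9\ge\frac{d_1+d_2+2B}{k-1}.\]
This proves \eqref{window}.

Since $q\ge b\ge d$, Corollary \ref{red}(c) applies in $V_0$ and in $V_2$. In a middle block,
\[y\ge t-\frac{q+1}2\ge\rho\Bigl(\frac mk+1+\frac{k-3}{2m}-\frac1k\Bigr)-2\ge\Bigl(2+\frac2k\Bigr)d\ge\frac{k-1}{k-2}(2d_1+l-6),\]
so it applies there too. Hence $G(k,n)$ is nondefective.

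\subsection{The varieties $G(4,n)$}

Here $V_2=\L^2L$ belongs to a defective Grassmannian, and we need the following fact.

\begin{lemm}\label{planes}
If $3s<\binom p2$, then $s$ general $\alpha$-spaces in $\L^2\CC^p$ are independent.
\end{lemm}

\begin{proof}
Add points to reach size $\binom p2$; at least one is added. Filter $\L^2\CC^p$ by the \emph{rows} $v_{j+1}\wedge\langle v_1,\dots,v_j\rangle$. An $\alpha$-space specialized through $v_{j+1}$ gives two general vectors in that row and leaves a point for the lower rows. Fill the rows from the top with $\alpha$-spaces, using a point for parity, and with points once the $\alpha$-spaces are exhausted. If a row of length $j\ge2$ could not be completed, all that remained would be the fewer than $j/2$ points left by that row. This is impossible, since the lower rows have dimension $\binom j2$.
\end{proof}

We use $q$ members of type IV, divided evenly between the middle blocks, and $f\le1$ of type V, whose line goes to the block with fewer tangent spaces. The other $a=t-q-f$ members have type I or II. Define $\chi$ by \eqref{chi} with $c=0$, and $z',z''$ as before.

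Choose $\ve\ge0$, and put $x_2=\max(0,-\chi)-\ve$ points in $V_2$ and the others in $V_0$. Give type II or its mirror image to as many members as possible, say $s$, subject to two conditions: both middle blocks keep nonnegative excess, and
\[\kappa=N_2-3q-fd_2-x_2-3s\ge1.\]
By Lemma \ref{planes}, applied modulo the tangent space in $V_2$ if $f=1$, this $\kappa$ is the codimension of $W_2$. Among these $s$ members $g$ are carriers. The remaining $a-s$ members are mobile.

\begin{lemm}\label{four}
Suppose that $q>l-2$, that condition (1) of Lemma \ref{transfer} holds, and that in each middle block
\begin{enumerate}
\item[(i)] the components span;
\item[(ii)] the components remain independent when only $\kappa-1$ mobile members are kept and the $\alpha$-space of each carrier is enlarged to $T_F$.
\end{enumerate}
Then the configuration spans.
\end{lemm}

\begin{proof}
Condition (2) of Lemma \ref{transfer} follows from (i), (ii) and the choice of $x_2$. Suppose that lemma produces $\omega$ and $(\xi_i)$. By (ii), at least $\kappa$ of the $\xi_i$ are nonzero. On each corresponding $E_i$ the two-form $\omega$ has an isotropic hyperplane, so it is degenerate.

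The form $\omega$ is not decomposable. Indeed, decomposable forms depend on $2(l-2)$ parameters, and each of the $q$ general $\alpha$-spaces in $W_2$ imposes two conditions on them. So degeneracy on $E_i$ is a nontrivial condition on $E_i$. But $\omega$ lies in $\PP(W_2^\perp)$, which has dimension $\kappa-1$ and does not depend on the $E_i$. It cannot be degenerate on $\kappa$ general planes $E_i$.
\end{proof}

By Corollary \ref{red}(c), conditions (i) and (ii) hold if
\begin{equation}\label{easy}
a+\lfloor q/2\rfloor\ge5(l-3)\quad\text{and}\quad a-s-\kappa\ge\tfrac13z_1+g_1(e+1)
\end{equation}
for each middle block, where $z_1$ is its remaining excess and $g_1$ is the number of carriers with an $\alpha$-space in it. For (ii) one first completes the list with points; the second inequality says that this does not lower $y$.

For $n\le34$ take the values of Table \ref{t4}, with $g=1$ if $\ve>0$ and $g=0$ otherwise. Condition (1) follows from Corollary \ref{red}(a),(b). Conditions (i) and (ii) follow from the same statements if $n\le22$, and from \eqref{easy} if $n\ge23$.

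For example, let $n=23$, so that $t=115$, $q=38$ and $\ve=12$. The block $V_0$ reduces to $86$ tangent spaces, two $\beta$-spaces and $27$ points, with $J=51$. It is spanned, by (b). Replacing the carrier gives $85$ tangent spaces, three $\beta$-spaces and $27$ points, of codimension $39=3e-\ve$ by (a). Finally $z'=z''=42$, $s=28$ and $\kappa=12$.

Let $n\ge35$. Take $f=0$, put all points in $V_0$, and so take $\ve=\max(0,-\chi)$. Choose $q$ maximal with
\[\lambda(q):=(t-q+\lfloor q/4\rfloor)d_0+3\lfloor q/4\rfloor+x\ge N_0.\]
Then $V_0$ is spanned, by Proposition \ref{group}. Maximality gives $j:=q\bmod4\le2$ and $\lambda(q)<N_0+d_0$. Hence $-4e-j(e+1)\le\chi\le d$.

Take $g=3$ if $\ve>0$, with $g_1\le2$ in each block. After the carriers are replaced, the components in $V_0$ are contained in a configuration of tangent spaces, points and full groups. Its size is $\lambda(q)-2d_0+3$ if $j\le1$ and $\lambda(q+2)$ if $j=2$. Both are less than $N_0$, so the components are independent and (1) holds.

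Since $N_+-8t\le e(l^2/4+3l/16+1)$, we have
\[z'+z''\ge l^2/4-11l/16-1+\min(\chi,0).\]
Also $|z'-z''|$ is $0$ for even $q$ and $3e+3$ for odd $q$. As $l\ge33$, this gives $z',z''\ge6$, so the carriers can be chosen. Finally $\kappa\le6e+6$ and $a-s=t-(N_2-\kappa)/3$, and \eqref{easy} follows from $t-N_2/3\ge6e+8$. Hence $G(4,n)$ is nondefective.

\subsection{The varieties $G(3,n)$}\label{k3}

Here several tangent spaces in a middle block would meet, so we do not split $V_1$.

\subsubsection*{Clusters and pieces}
To \emph{place} a tangent space or a $\beta$-space is to specialize it to $T_{\mu\wedge Q_i}$ or to $\mu\wedge Q_i\wedge U$. Here $\mu\in M$ is general, and $Q_i\subset L$ is general of dimension $2$ or $1$ respectively.

A \emph{cluster} is an ordered list of members placed at the same $\mu$, together with an integer $i_0\ge0$. Let $\mu,\mu'$ be a basis of $M$, and let $w\in L$ be general. We reach the cluster by using the vector $\mu+\zeta^iw$ for the $i$-th member if $i\le i_0$, and $\mu+\zeta^i\mu'$ otherwise. For $i<j$ the limit then also contains $w\wedge Q_i\wedge Q_j$ if $i\le i_0$, and $\mu'\wedge Q_i\wedge Q_j$ if $i>i_0$. It has the same dimension as the sum of the members.

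In $V_0$ a placed tangent space leaves the $\beta$-space $Q_i\wedge L$. A cluster leaves in addition the \emph{piece} $\sum_{i\le i_0<\infty,\ j>i}w\wedge Q_i\wedge Q_j$, to which its $\beta$-spaces are \emph{attached}. We use five clusters, named by the dimension of the piece. The last row of the table is explained below.
\[\begin{array}{c|ccccc}
\text{piece}&4&8&12&2&6\\\hline
\text{members}&T,T&T,T,T&T,T,T&\beta,T&\beta,T,T,T\\
i_0&1&1&2&1&1\\
\text{loads}&(2,1;1)&(3,2;1,1)&(3,2,2,1;1)&(1;1)&(3;1,1,1)
\end{array}\]
The same limit for two $\beta$-spaces, with $i_0=1$, lies in a tangent space. So \emph{two $\beta$-spaces are independent of a given subspace whenever a tangent space is.}

\subsubsection*{Steps}
A \emph{state} consists of $t$ tangent spaces, $q$ $\beta$-spaces, $x$ points, and pieces of total dimension $D$. Put $R=3t+q$.

In a \emph{step} we place $b$ tangent spaces and $c$ unattached $\beta$-spaces, singly or in clusters, and create pieces of total dimension $D'$. We also specialize the vector $w$ of each old piece to a general $\nu\in M$. The new state in $\L^3L$ has $t-b$ tangent spaces, $q-c+b$ $\beta$-spaces and the new pieces. Put
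\[\pi=2b+c,\qquad h=l-\pi,\qquad\rho=\lceil\pi/2\rceil.\]
Before points are added, the excess of $V_1\oplus V_2=M\wedge\L^2U$ is
\begin{equation}\label{chi3}
\chi=2R+\pi(l-3)+c+D-D'-l^2.
\end{equation}

If $\pi$ is odd, the \emph{layer} is the subspace $M\wedge\L^2U$, with quotient $\L^3L$. If $\pi$ is even, the layer is $V_1$, and we give type I or II, in a general basis of $M$, to the unplaced tangent spaces.

Let $Q=\bigoplus Q_i$, and let $v_1,\dots,v_h$ be a basis of $L/Q$. Put $U_j=Q+\langle v_1,\dots,v_j\rangle$, adding $M$ if $\pi$ is odd. Modulo the placed members, the layer is filtered by a \emph{core} of dimension $D'$ and by \emph{rows} $v_j\wedge U_{j-1}\wedge M$. We count dimensions in units of two. The core has capacity $D'/2$, and row $j$ has capacity $\rho+j-1$.

The unplaced members meet the layer in the following spaces, where $\dim E=3$, $\dim F=2$ and $F\subset E$:
\[\L^2E\wedge M\ \ (2;1),\qquad\L^2E\wedge\nu+F\wedge M\ \ (1;1),\qquad F\wedge M\ \ (\,;1).\]
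These come from an unplaced tangent space not of type II, one of type II, and an unattached $\beta$-space. The symbols list their \emph{loads}, which arise as follows. Specialize one vector of a member to $v_j$ and its other vectors into $U_{j-1}$. The member splits into a load in row $j$ and a smaller member below that row. The loads after the semicolon are \emph{final}: they come from spaces $F\wedge M$, which may also be left for the core.

A piece with its attached $\beta$-spaces splits in the same way, with the loads in the table. In the order of the cluster, the first vector of a plane $Q_i$ with $i\le i_0$ gives $p\wedge M+Q_{>i}\wedge\nu$, where $p$ is the second vector and $Q_{>i}=\bigoplus_{j>i}Q_j$. The second vector, or a one-dimensional $Q_i$, gives $Q_{>i}\wedge\nu$.

A \emph{schedule} assigns the loads of each member to strictly decreasing rows, except that final loads may share a row. It must fill each row $j>j_0$ exactly, for some $j_0\in\{0,1\}$. The remaining loads must be final and must fill exactly the \emph{bottom block}, formed by the core and the rows $j\le j_0$. If the total load is too large we first shrink some members, using $(2;1)\supset(1;1)\supset(\,;1)$. If it is too small we add members $(\,;1)$.

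\begin{lemm}\label{layer}
Suppose that a schedule exists and that no load exceeds $\rho$. For each vector $\mu$ used in placing, let $\pi_\mu=\sum\dim Q_i$ over the members placed at $\mu$, and let $D_\mu$ be the dimension of their piece. Assume
\[\pi_\mu\le\rho\quad\text{and}\quad D_\mu+j_0\pi_\mu\le D'/2+j_0\rho.\]
Then the members have maximal rank in the layer.
\end{lemm}

\begin{proof}
We treat each row, and the bottom block, separately. A block of capacity $s$ is a $2s$-dimensional quotient of $Y\otimes M$, where $Y=U_{j-1}$ or $Y=\L^2U_{j_0}$. Its dual $K$ is a space of maps $M\to Y^*$. The maps that kill a given $\mu$ form a subspace of dimension $\pi_\mu+j-1$ for a row, and $D_\mu+j_0\pi_\mu$ for the bottom block. Here $\pi_\mu=D_\mu=0$ for unused $\mu$. This dimension is at most $s$, and is less than $s$ for general $\mu$.

Fix an element of $\PP K$. If it has rank two, annihilating the loads imposes $2s$ conditions on their parameters. For the bottom block we use that two independent linear forms cut a Grassmannian in codimension two. If it has rank one, the number of conditions is at least $s$, unless it kills the vector $\nu$ of some member. In that case the number is at least $s-\rho=j-1$. In every case the number of conditions exceeds the dimension of the corresponding locus in $\PP K$. So general loads span the block.
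\end{proof}

Schedules are found by the following rule. Put the loads of each piece in consecutive rows from the top. Then fill the rows from the top with the first loads of the other members, using a final load only for parity or when no first load is left. The rule succeeds with $j_0=1$ under the following condition.
\begin{itemize}
\item[$(\star)$] The pieces avoid row $1$ and leave two free units in every row. There are at least $h+\rho+D'/2$ other members, not all with loads $(2;1)$.
\end{itemize}
Indeed, while first loads remain, each row uses at most one final load and makes at least one available. By the count, the first loads run out in a row $j\ge2$, and enough final loads are available to complete it. After that all remaining loads of these members are available.

An \emph{ordinary step} uses $\max(0,-\chi)$ points to span $V_1\oplus V_2$. For odd $\pi$ this is Lemma \ref{layer}. For even $\pi$ the excess of $V_1$ is $\chi+h$. If it is positive, give type II to $\min((\chi+h)/2,\lceil h/2\rceil)$ members. Each moves two dimensions to $V_2/Q$, which has dimension $h$. In both cases the state spans if the new state does, and its excess drops by $\max(0,\chi)$.

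When there are too few points we use the next lemma.

\begin{lemm}\label{three}
Consider a step with $c=0$, $\chi+h\ge2$ and $\ve:=-\chi-x>0$. Put $a=t-b$ and $\eta=h-3$. Assume that the new state spans without points. Assume also that it spans with $2(l-3)-\ve$ points after one tangent space is replaced by a $\beta$-space. Suppose that Lemma \ref{layer} applies to this step, and also to the list obtained by placing one more tangent space and keeping only $\eta-1$ unplaced ones. If
\begin{equation}\label{ineq}
\eta\,(2b+2-\max\pi_\mu)+\binom\eta2>2q+D+2(a-1)+\frac{4\eta}3,
\end{equation}
then the state spans.
\end{lemm}

\begin{proof}
Put the points in $V_2$. Take one carrier, and let the other $a-1$ unplaced tangent spaces be mobile. Then $\kappa=h-2-x$. The enlarged carrier $T_F\wedge u+F\wedge M$ is the contribution of one more placed tangent space. Write $\bar Q=Q+F$. The second use of Lemma \ref{layer} shows that $W'$ is independent of any $\eta-1$ of the $A_i$, since \eqref{ineq} leaves room for them.

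Thus Lemma \ref{transfer} applies. Suppose it produces $\omega\in(L/\bar Q)^*$ and $(\xi_i)$. At least $\eta$ of the $\xi_i$ are nonzero. Put $L'=\ker\omega$, and let $f$ be the number of $E_i$ contained in $L'$. For the other indices, $\xi_i=F_i\wedge m_i$ with $F_i=E_i\cap L'$ and $m_i\in M$.

The $F_i$ with $m_i\ne0$ span $L'/\bar Q$. Otherwise a decomposable element of $\L^2(L/\bar Q)^*$ would vanish on $\eta$ of the $E_i$. But these forms depend on $2(\eta-1)$ parameters, and each $E_i$ imposes two conditions. Choose a basis of $L'/\bar Q$ from these planes and count row by row. Modulo the placed members, the space
\[\Theta=\sum F_i\wedge L'\wedge m_i\]
then has dimension at least the left side of \eqref{ineq}.

On the other hand, $\omega$ depends on at most $\eta$ parameters. With $\omega$ fixed, the relation $\sum\xi_i\in W'$ therefore persists on a subvariety of codimension at most $\eta$ of the variety of all $(E_i)$. In particular $3f\le\eta$. Differentiate the relation along this subvariety, keeping fixed the planes contained in $L'$. The derivatives of the other $F_i$ fill a subspace of codimension at most $\eta-3f$. Hence $\Theta$ has dimension at most $\eta-3f$ modulo $W'+\sum\L^2(E_i\cap L')\wedge M$. Modulo the placed members it has dimension at most $2q+D+2(a-1)+\eta+f$. This contradicts \eqref{ineq}.
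\end{proof}

\subsubsection*{The induction}
Let $\mathcal B(n)$ be the statement that every state without pieces and of size at least $N$ spans. Besides nondefectivity, we prove $\mathcal B(n)$ for $n\ge20$ not divisible by $3$, with $n\ne23,26$.

For $n=23$ and $26$ we have $N-rd=2$ and $10$. There Corollary \ref{red} and nondefectivity give $\mathcal B(n)$ for states with $q\ge8$ and $q\ge9$ respectively, which is all we shall use.

By Proposition \ref{group} and the observation on two $\beta$-spaces, $\mathcal B(n)$ reduces to the states $(t,q)=(r,0),(r,1),(r,2),(r+1,0)$. Let $\sigma$ now denote the size of such a state minus $N$, and add $x=\max(0,-\sigma)$ points. In proving $\mathcal B(n)$ we may assume $x<n-2$, since otherwise a $\beta$-space can be added. Put
\[\tau=2R-\frac{n(n-1)}3=\frac{4t+2\sigma}{n-2}.\]
In the three general cases below, all steps satisfy $(\star)$ and the inequalities of Lemma \ref{layer}.

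\emph{Case $n=3b+1$, $b\ge7$.} Place $b$ tangent spaces singly. Then $h=b-1$ and $\chi=\tau-b-1$. Since $5.2\le4t/(n-2)\le b$, we have $\chi\le\max(0,\sigma)$, and the even integer $\chi+h$ is at least $2$. If $\chi+x\ge0$ the step is ordinary. Otherwise we use Lemma \ref{three}. Its inequality follows from
\[(b-4)\bigl(2b+\tfrac{b-5}2\bigr)>2(r-b+1)+\tfrac43(b-4).\]
This reads $45>44$ for $b=7$, and holds for $b\ge8$ because $r\le b^2/2+5b/18+1/9$. We conclude by $\mathcal B(n-2)$.

\emph{Case $n=3b-1$, $b\ge11$.} First place $b$ tangent spaces with $D'=4(b-2)$, using pieces $12$ and at most two pieces $4$. Then place $b-2$ tangent spaces singly. The values of $h$ are $b-3$ and $b-1$, and both steps have $\chi=\tau-b-\frac13$. Since $7.4\le4t/(n-2)\le b$, we have $2\chi\le\max(0,\sigma)$ and $\chi+h\ge2$.

Each step is ordinary if enough points remain, and otherwise uses Lemma \ref{three}. The required inequalities follow from
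\begin{align*}
(b-6)\bigl(2b-4+\tfrac{b-7}2\bigr)&>2(r-b+1)+\tfrac43(b-6),\\
(b-4)\bigl(2b-4+\tfrac{b-5}2\bigr)&>2(r-b+3)+4(b-2)+\tfrac43(b-4).
\end{align*}
They hold for $b=11$, where $r=56$, and for $b\ge12$, where $r\le b^2/2-7b/18+1/7$.

If Lemma \ref{three} is used in the first step, it also requires a state with one tangent space replaced by a $\beta$-space. That state has at least $b$ points, and its second step has excess $\chi-4\ge-b$, so it is ordinary. We conclude by $\mathcal B(n-4)$.

\emph{Case $n=3b$, $b\ge7$.} Only the states \eqref{tx} are needed. The number $i=3\tau-2b$ is even, and $18\sigma=i(9b-8)-10b$. We use up to three ordinary steps, with $\pi=2b,\ 2b-2,\ 2b-4$. The first two create pieces $4$ of total dimensions $D_1$ and $D_2$. Only the third places $\beta$-spaces, say $c$ of them. By \eqref{chi3},
\[\chi_1=\tau+b-4-D_1,\qquad\chi_1+\chi_2=2\tau-6-D_2,\qquad\chi_1+\chi_2+\chi_3=i-b-2+c.\]
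After three steps $q$ is divisible by $3$. So Proposition \ref{group} and the nondefectivity of $G(3,n-6)$ finish the proof.

If $\sigma\le0$, then $i\le0$ and $\tau\ge0$. Take $c=0$, and take for $D_1,D_2$ the least nonnegative multiples of $4$ with $\chi_1,\chi_2\le0$. These two steps use at most $6$ points, and $2$ if $b=9$. We have $x\ge6$ unless $b=9$, where $x=5$. The third step needs at most $b+2-i-x\le4b/9+2$ further points. At least $4b/3-1$ unattached $\beta$-spaces are present, and each group of them gives two points. This suffices for $b\ge9$. For $b=7$ one further point is needed, and for $b=8$ none.

If $\sigma>0$ and $i\ge6$, then $\sigma\ge\tau+b-4$. For $b\ge8$, one step with $D_1=0$ and $\mathcal B(n-2)$ suffice.

If $i=2$ or $4$, then $b\equiv i\pmod9$. For $b\ge13$ we have $\sigma\ge8$. Take $D_1,D_2$ maximal with $\chi_1,\chi_2\ge0$, and take $c$ even with $\chi_3\in\{0,1\}$. The excess drops by at most $7$. Put $\lambda=\chi_1+\chi_2\le6$. Then $c\le b+3-i+\lambda$, which is at most $2b-4$ and at most the number $4b/3+2-i/3+\lambda/2$ of unattached $\beta$-spaces.

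This leaves only $t=r+1$ for $n=21$ and $n=33$.

\emph{The remaining states.} They are listed in Table \ref{t3}. Every step there has a schedule, obtained by the rule above and satisfying Lemma \ref{layer} for $j_0=0$ or $1$.

For example, take the second step for $n=19$, $t=20$. The rows have capacities $10,9,\dots,5$. The two pieces put $6,4,4,2$ units in the first four rows. The nine tangent spaces are distributed as $2,2,2,2,1$ in the first five. The eleven final loads fill the rest.

Each last state spans by Corollary \ref{red}, by the observation on two $\beta$-spaces, or by $\mathcal B(22)$ or $\mathcal B(25)$. Three points need comment.

\begin{enumerate}
\item Two lines end with a piece $2$, say $w\wedge v\wedge F$, where $w$ and $v$ are general. Without it, the state has codimension at most one. A form vanishing on the piece for all $w,v$ descends to $\L^3(L/F)$. The other members span that space by Corollary \ref{red}, so the form is zero.
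\item For $n=33$, one group of unattached $\beta$-spaces is reduced before the third step.
\item The first step for $n=23$, $t=29$ follows Lemma \ref{three} with $\ve=\kappa=1$, although \eqref{ineq} fails. Here $\omega$ does not depend on the $E_i$. So the $F_i$ are $20$ general planes in the fixed hyperplane $L'$. Lemma \ref{layer} applies in $L'$ with nine placed tangent spaces and total capacity $31$. It shows that the spaces $F_i\wedge M$ are independent modulo $W'$, which is the required contradiction. The second state required by Lemma \ref{three} has $(t,q,x)=(20,9,35)$ and two pieces $12$. The ordinary step $(6,0)$ takes it to $(14,15,28)$ in $\L^3\CC^{19}$, which spans.
\end{enumerate}

Hence $G(3,n)$ is nondefective. This completes the proof of Theorem \ref{main}. \qed

\appendix
\section{Parameters for small $n$}

\begin{table}[h]
\caption{The first cases with $k\ge5$.}\label{t5}
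$\begin{array}{c|cccccc}
(k,n)&(5,17)&(5,18)&(5,19)&(5,20)&(5,21)&(6,17)\\\hline
r&101&129&163&204&251&184\\
\chi\text{ for }t=r&-5&-6&-6&0&-9&-6\\
\chi\text{ for }t=r+1&5&4&4&&1&6\\
(c,f,q)&(0,3,52)&(0,4,63)&(0,3,77)&(8,0,84)&(0,1,110)&(0,12,105)
\end{array}$
\end{table}

\begin{table}[h]
\caption{The values of $q$ for $G(4,n)$. A star means $f=1$. A subscript gives $\ve$, which is otherwise zero.}\label{t4}
$\begin{array}{c|ccccccccc}
n&17&18&19&20&21&22&23&24&25\\
r&44&53&63&74&86&100&115&131&148\\\hline
t=r&20&22&25_1&28&31&34^*&38_{12}&41_{34}&45\\
t=r+1&20&22^*&25^*&28^*&31_{18}&34^*&&42&45^*\\\hline\hline
n&26&27&28&29&30&31&32&33&34\\
r&167&188&211&235&261&288&318&349&383\\\hline
t=r&49&53^*&58_2&62_{27}&67_{18}&72&77&82&87_{11}\\
t=r+1&49^*&54&58^*&62^*&&72_2&77&82_{13}&88
\end{array}$
\end{table}

\begin{table}[h]
\caption{The remaining states for $G(3,n)$. A step is written $(b,c;\text{new pieces})$. The last column gives $(t,q,x)_l$ in $\L^3\CC^l$. A dagger marks a remaining piece $2$.}\label{t3}
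\small
$\begin{array}{c|c|l|l|l}
n&(t,q,x)&\text{steps}&\chi&\text{last state}\\\hline
17&(15,0,35)&(5,0)&-15&(10,5,20)_{15}\\
17&(16,0,0)&(6,0;4,4),(4,1;2)&7,0&(6,9,0)_{13}^\dagger\\
18&(17,0,34)&(5,0)&-24&(12,5,10)_{16}\\
18&(18,0,0)&(6,0)&8&(12,6,0)_{16}\\
19&(19,0,38)&(6,0)&-7&(13,6,31)_{17}\\
19&(20,0,0)&(7,0;12,12),(4,1)&3,0&(9,10,0)_{15}\\
20&(21,2,12)&(6,1;4,4),(5,1)&-6,0&(10,11,6)_{16}\\
20&(22,0,0)&(7,0;8,8),(5,1;4,4),(4,2;2,2),&2,0,2,&\\
&&(1,6),(1,5),(2,2),(0,4)&0,0,0,0&(2,0,0)_6\\
21&(25,0,0)&(7,0)&13&(18,7,0)_{19}\\
23&(29,0,2)&(8,0;12,12),(6,1;8,6),(3,5),(5,1;2)&-3,0,0,0&(7,15,0)_{15}^\dagger\\
23&(30,0,0)&(8,0)&27&(22,8,0)_{21}\\
26&(37,0,10)&(9,0;12,12),(7,0)&0,-8&(21,16,2)_{22}\\
26&(38,0,0)&(9,0)&30&(29,9,0)_{24}\\
29&(46,0,20)&(10,0;12,12,4,4),(8,0)&-5,-5&(28,18,10)_{25}\\
29&(46,1,0)&(9,1)&6&(37,9,0)_{27}\\
33&(60,0,0)&(11,0;4,4,4),(9,2;8),(3,12)&3,1,-1&(38,6,1)_{27}
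\end{array}$
\end{table}

\clearpage
\begin{thebibliography}{99}
\bibitem{AOP} H. Abo, G. Ottaviani, C. Peterson, \emph{Non-defectivity of Grassmannians of planes}, J. Algebraic Geom. 21 (2012), 1--20.
\bibitem{AH} J. Alexander, A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995), 201--222.
\bibitem{BDG} K. Baur, J. Draisma, W. A. de Graaf, \emph{Secant dimensions of minimal orbits: computations and conjectures}, Experiment. Math. 16 (2007), no.~2.
\bibitem{BC} A. Taveira Blomenhofer, A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335.
\bibitem{Bor} A. Boralevi, \emph{A note on secants of Grassmannians}, Rend. Istit. Mat. Univ. Trieste 45 (2013), 67--72.
\bibitem{CGG} M. V. Catalisano, A. V. Geramita, A. Gimigliano, \emph{Secant varieties of Grassmann varieties}, Proc. Amer. Math. Soc. 133 (2005), 633--642.
\bibitem{CC} L. Chiantini, C. Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. 354 (2002), 151--178.
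\bibitem{GO} F. Galuppi, A. Oneto, \emph{Secant non-defectivity via collisions of fat points}, arXiv:2104.02522.
\bibitem{GH} P. Griffiths, J. Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 355--452.
\bibitem{HH} R. Hartshorne, A. Hirschowitz, \emph{Droites en position g\'en\'erale dans l'espace projectif}, Lecture Notes in Math. 961 (1982), 169--188.
\bibitem{MM} A. Massarenti, M. Mella, \emph{Bronowski's conjecture and the identifiability of projective varieties}, arXiv:2210.13524.
\bibitem{McG} B. McGillivray, \emph{A probabilistic algorithm for the secant defect of Grassmann varieties}, Linear Algebra Appl. 418 (2006), 708--718.
\end{thebibliography}
\end{document}
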